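\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\lin}[1]{\langle #1\rangle}

\begin{document}
\title{Variable Metric Search Minimizes Approximately Convex Functions with $\tilde O(n^{5/2})$ Evaluations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study gradient-free minimization of a function that is uniformly within $\delta$ of a bounded, possibly non-smooth convex function on a convex body in $\R^n$. Accuracy $\eps$ is known to be attainable with polynomially many evaluations for $\delta$ up to $\eps/n$, and in general not beyond, up to logarithmic factors. The best classical bound we know of at this threshold is $\tilde O(n^{4.5})$ evaluations. We show that (i) $\tilde O(n^{5/2})$ evaluations suffice at the threshold, up to logarithmic factors in $\delta$, and (ii) $\tilde O(n^2)$ evaluations, the optimal number for exact values, suffice for $\delta\le\eps/n^{3/2}$. Both bounds follow from one theorem, which also allows random noise. The algorithm samples from Gaussian distributions with a variable metric. Its analysis rests on a potential built from moment measures, which registers progress from cuts that are too shallow for the usual volume arguments. The result concerns the number of evaluations: we do not obtain polynomial running time.
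\end{abstract}

\section{Introduction}

Randomized gradient-free methods are mostly applied to functions that are neither smooth nor evaluated exactly, and often not quite convex. Stich, M\"uller and G\"artner~\cite{SMG} showed that on smooth convex functions a learned metric can remove the dependence of Random Pursuit on the conditioning of the problem. They ended with four open directions: constraints, non-smooth functions, functions that are convex only on a large scale, and noise. This paper treats all four in one model. For large-scale convexity we use uniform closeness to a convex function, as in~\cite{BLNR,RL}. This differs from the notion in~\cite{HKL} to which~\cite{SMG} refers.

Let $K\subset\R^n$, $n\ge2$, be a known convex body. We consider
\begin{equation}\label{eq:problem}
\min f(x)\quad\text{subject to}\quad x\in K,
\end{equation}
where $f\colon K\to[0,1]$ is convex and otherwise arbitrary. A query at $x\in K$ returns
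\begin{equation}\label{eq:oracle}
g(x)+\xi,\qquad\text{where}\quad \sup_{K}|g-f|\le\delta .
\end{equation}
The function $g$ is fixed in advance and need not be continuous. The noise $\xi$ is drawn afresh from a law that may depend on $x$, and satisfies $\E e^{t\xi}\le e^{\sigma^2t^2/2}$ for all $t$. The case $\sigma=0$ is the minimization of an \emph{approximately convex} function $g$. The symbol $\tilde O$ hides powers of $\log(n/\eps)$.

For exact values, $\tilde O(n^2)$ queries suffice. This is due to Protasov~\cite{Pro}. Lee, Sidford and Vempala~\cite{LSV} obtained it in polynomial time, with a tolerance $\delta$ far below $\eps/n$. Near-quadratic lower bounds were proved recently by Kerger~\cite{Ker} for deterministic algorithms and by Zhang et al.~\cite{ZZQL} for randomized ones.

Belloni, Liang, Narayanan and Rakhlin~\cite{BLNR} showed that simulated annealing tolerates $\delta=\eps/n$ with $\tilde O(n^{4.5})$ queries. Risteski and Li~\cite{RL} proved that for $\eps\le n^{-1/2}$ this tolerance is optimal, up to logarithmic factors, among all algorithms with polynomially many queries. Li and Zhang~\cite{LZ} reduced the count to $\tilde O(n^3)$ with \emph{quantum} queries. For $\delta=0$ and $\sigma$ of order one, bandit methods~\cite{FHLM,BJLR} need $\tilde O(n^3/\eps^2)$ queries, and Rajaraman and Han~\cite{RH} proved a lower bound of order $n^{5/2}/\eps^2$ for small $\eps$.

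Our result is the following.

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ with the following property. Let $0<\eps\le\frac12$, $\sigma\ge0$ and $0\le\delta\le c\,\eps/(n\log^{13}(n/\eps))$. For every convex body $K\subset\R^n$ there is a randomized algorithm that makes at most
\[
C\log^C(n/\eps)\left(n^2+n^{7/2}\,\frac{\delta}{\eps}+n^3\,\frac{\sigma}{\eps}+n^3\,\frac{\sigma^2}{\eps^2}\right)
\]
queries and, for every instance of \eqref{eq:problem}--\eqref{eq:oracle}, returns with probability at least $3/4$ a point $x\in K$ with $f(x)\le\inf_Kf+\eps$.
\end{theorem}

For $\sigma=0$ and the largest admissible $\delta$, this is $\tilde O(n^{5/2})$. It improves the bound of~\cite{BLNR} by a factor $n^2$, at the price of logarithmic factors in $\delta$, and it is below the quantum bound of~\cite{LZ}. For $\delta\le\eps/n^{3/2}$ and $\sigma\le\eps/n$ it is $\tilde O(n^2)$, so errors of this size cost only logarithmic factors. Unlike the algorithm of~\cite{BLNR}, ours is not computationally efficient.

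Two examples indicate the difficulty. For $f(x)=\|x\|_\infty$, the value at a Gaussian point fluctuates by an amount comparable to the value itself, up to logarithms. Estimators that use each value separately, as bandit methods do, treat this fluctuation as noise even if $\sigma=0$. This suggests computing subgradients and cutting instead. To average out $g-f$, however, the subgradient must be taken at a point of a rather wide Gaussian distribution. For $f(x)=\|x\|_2$, such a cut can pass so far from the center of the localization set that it removes almost no volume.

We deal with the two problems separately. First, we compute usable subgradients by refining the sampling scale along a random path until the function looks affine. Second, we measure progress by two potentials whose sum drops by a constant even after such a shallow cut.

Several ingredients come from earlier work. The passage to a prior distribution by minimax duality follows Bubeck, Dekel, Koren and Peres~\cite{BDKP}. Our metric is Lewis' position~\cite{Lew}. Gaussian gradient estimators are standard~\cite{NS}, and the idea of differentiating at random points where a convex function is nearly affine appears in~\cite{LSV}. The potentials are the optimal values of two known variational problems~\cite{DSS,CK,San}. To our knowledge, their use as potentials for a cutting method is new.

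Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:def} introduces the metric and the potentials. Section~\ref{sec:sub} analyzes the subgradient estimator. Section~\ref{sec:conv} proves single step progress and global convergence, and Section~\ref{sec:disc} discusses what remains open.

\section{The Variable Metric Scheme}\label{sec:alg}

Put $L=\lceil C_0\log(n/\eps)\rceil$, where $C_0$ is a sufficiently large universal constant. The constants $c,C$ in the proofs do not depend on $C_0$. A quantity is \emph{negligible} if it is at most $C(nL/\eps)^Ce^{-cL}$. For large $C_0$ it is then smaller than any fixed power of $\eps/(nL)$. We assume $\delta\le\eps/(nL^{13})$ and prove the accuracy $5\eps$. Theorem~\ref{thm:main} follows by rescaling $\eps$.

\subsection{The reduced oracle}\label{sec:red}

By John's theorem we may assume $B\subset K\subset nB$, where $B$ is the Euclidean unit ball. Let $K'=(1-\eps)K$ and $f^\circ=\min_{K'}f$. Convexity gives $f^\circ\le\inf_Kf+\eps$. Every point of $K'$ has its $\eps$-neighbourhood in $K$, so $f$ is $1/\eps$-Lipschitz on $K'$.

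Put $\delta_0=\eps/(n^2L^{14})$ and $\bar\sigma=\min\{\sigma\sqrt L,\eps/\sqrt L\}$. A \emph{reduced query} at $x\in K'$ does the following:
\begin{itemize}
\item it moves $x$ to the nearest point of a fixed finite $\eps\delta_0$-net of $K'$;
\item it averages $\max\{1,\lceil L^2\sigma^2/\eps^2\rceil\}$ answers at that point;
\item it rounds the average to the nearest multiple of $\delta_0$.
\end{itemize}
The averaged noise exceeds $\bar\sigma$ in absolute value with probability at most $2e^{-L/2}$. We replace its law by the law conditioned on not exceeding $\bar\sigma$. This changes its mean negligibly. We will make at most $n^3L^{31}$ reduced queries, so it changes the success probability by less than $1/20$.

The reduced oracle now has finitely many query points and finitely many possible answers. Its mean answer at $x$ is within $\delta_1:=\delta+3\delta_0$ of $f(x)$. Each answer is within $\sigma_1:=2\bar\sigma+\delta_0$ of its mean. We have
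\begin{equation}\label{eq:T}
\delta_1\le\frac{\eps}{nL^{12}},\qquad T:=16(\sqrt n\,\delta_1+\sigma_1)\in[\delta_0,\eps].
\end{equation}
An \emph{instance} is a function $f$ together with such a reduced oracle. We write $Y(x)$ for a fresh answer at $x$.

\subsection{The scheme for a given prior}

By minimax duality (Section~\ref{sec:global}) it suffices to find an algorithm for every finitely supported prior on instances. Fix such a prior.

Each instance has a minimizer $x^\circ$ of $f$ on $K'$. Let $Z$ be uniform on $\{\pm e_i/2:1\le i\le n\}$, independent of everything else. Define the \emph{target}
\begin{equation}\label{eq:target}
y=(1-\eta)x^\circ+\eta Z,\qquad\eta=\eps/L .
\end{equation}
Then $y\in K'$ and $f(y)\le f^\circ+\eta$. Every posterior law of $y$ has finite support and is not carried by a hyperplane.

One round of the algorithm is as follows. All vectors called $z$ or $w$, with or without indices, are independent standard Gaussian vectors.

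\medskip
\noindent\fbox{\parbox{0.96\linewidth}{
\begin{enumerate}
\item Let $\mu$ be the posterior law of $y$ and $m$ its mean. If the posterior probability of $f(m)>f^\circ+3\eps$ is below $1/10$, return $m$.
\item Pass to the coordinates of Lemma~\ref{lem:metric}, in which $m=0$.
\item Put $\theta=L^{-3}$ and $\beta=L^{-2}$. Draw $t$ uniformly from the numbers $\frac12(1+\beta)^j$, $0\le j<\lfloor L^2/2\rfloor$. Set $u=t\theta z$.
\item With $M=L^{-7}$, compute
\[\Lambda=\eps+\max_{1\le j\le L}\max_{\pm}\bigl(Y(u\pm Mw_j)-Y(u)\bigr)_+ .\]
\item Apply the estimator of Section~\ref{sec:sub} to $w\mapsto Y(u+Mw)$. Call its output $Mv$.
\item Update the posterior with all answers.
\end{enumerate}}}
\medskip

All Gaussian vectors that a round might need are drawn at its start. If one of them has $\kappa$-norm larger than $L^2$ (see Lemma~\ref{lem:metric}), the round is \emph{skipped} and makes no queries. We will see that otherwise all queries lie in $K'$.

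\section{Definitions and Notation}\label{sec:def}

We write $|\cdot|$ for the Euclidean norm, $\gamma$ for the standard Gaussian measure, and $\|X\|_p=(\E|X|^p)^{1/p}$. For $s>0$, the Gaussian smoothing of a function $\psi$ is $\psi_s(x)=\E\psi(x+sw)$.

\subsection{Gaussian tails}

Borell's lemma~\cite{Bor} implies that a symmetric convex set $D$ with $\gamma(D)\ge3/4$ satisfies $\gamma(\R^n\setminus rD)\le e^{-r/2}$ for $r\ge1$.

\begin{lemma}\label{lem:tail}
Let $\varphi\colon\R^n\to\R$ be even and convex with $\varphi(0)=0$. Suppose $\gamma\{\varphi\le\Lambda\}\ge3/4$ for some $\Lambda>0$. Then for $0<s\le1/L$,
\[
\Prob\bigl(\varphi(sw)>sL\Lambda\bigr)\le e^{-L/2}.
\]
If moreover $\varphi$ is $G$-Lipschitz with $G/\Lambda\le(nL/\eps)^{20}$, then $\|\varphi(sw)\|_4\le2sL\Lambda$.
\end{lemma}
\begin{proof}
Let $D=\{\varphi\le\Lambda\}$. If $w\in LD$, convexity gives $0\le\varphi(sw)\le sL\varphi(w/L)\le sL\Lambda$. The event $w\notin LD$ has probability at most $e^{-L/2}$. By Cauchy--Schwarz it contributes at most $CGs\sqrt n\,e^{-L/16}\le sL\Lambda$ to the fourth norm.
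\end{proof}

\subsection{The metric}

Let $\mu$ be a finitely supported probability measure with mean $m$, not carried by a hyperplane. It defines a pair of dual norms
\[
\|a\|_\mu=\int|\lin{a,y-m}|\,d\mu(y),\qquad \kappa(x)=\sup_{a\ne0}\frac{\lin{a,x}}{\|a\|_\mu}.
\]

\begin{lemma}\label{lem:metric}
There are affine coordinates in which $m=0$ and $\int yy^T/|y|\,d\mu=I$, the integrand being $0$ at $y=0$. In these coordinates:
\begin{enumerate}
\item[(i)] $\int|y|\,d\mu=n$, and $|a|\le\|a\|_\mu$ for all $a$;
\item[(ii)] $\Prob(\kappa(w)>L^2)\le e^{-L/2}$;
\item[(iii)] every $x$ with $\kappa(x)\le1/2$ lies in the convex hull of the support of $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $P\mapsto\int|P(y-m)|\,d\mu-\log|\det P|$ attains its minimum over invertible matrices, because the first term is a norm of $P$. Differentiating along $(I+sE)P$ for all matrices $E$ gives the identity in the coordinates $P(y-m)$.

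Taking the trace gives the first part of (i). The second follows from $|\lin{a,y}|\ge\lin{a,y}^2/(|a||y|)$.

For (ii), let $\hat y=y/|y|$ and $r=\sqrt{2\log n}$. Since $w=\int y\lin{\hat y,w}\,d\mu$, part (i) yields
\[
\kappa(w)\le r+\int|y|\,|\lin{\hat y,w}|\,\mathbf 1\{|\lin{\hat y,w}|>r\}\,d\mu .
\]
The last term has expectation at most $ne^{-r^2/2}=1$. Hence $\Prob(\kappa(w)\le L)\ge3/4$ by Markov's inequality, and Borell's lemma applies.

For (iii), the set $\{\int\chi(y)y\,d\mu:|\chi|\le1\}$ has support function $\|\cdot\|_\mu$, so it is the unit ball of $\kappa$. Thus $x=\int\chi y\,d\mu$ with $|\chi|\le1/2$. The function $1+\chi-\int\chi\,d\mu$ is a probability density with respect to $\mu$, and its barycenter is $x$.
\end{proof}

If $\mu$ is carried by $K'\subset nB$, then (i) shows that the map from the new coordinates to the old ones is $2n$-Lipschitz. So $f$ is $2n/\eps$-Lipschitz on $K'$ in the new coordinates.

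\subsection{Two potentials}\label{sec:pot}

For $\mu$ as above, define
\[
H(\mu)=\inf_q\ -\!\int\log q\,d\mu,\qquad
\Psi(\mu)=\inf_\rho\ \bigl\{W(\rho,\mu)-\Ent(\rho)\bigr\}.
\]
Here $q$ ranges over log-concave probability densities, and $\rho$ over probability densities with finite first moment and mean zero. Further, $\Ent(\rho)=-\int\rho\log\rho$, and $W(\rho,\mu)$ is the supremum of $\E\lin{p,y}$ over all couplings of $p\sim\rho$ and $y\sim\mu$. Both potentials are concave in $\mu$. We use the following descriptions of the minimizers.

\begin{fact}[{D\"umbgen, Samworth, Schuhmacher~\cite[Section~2]{DSS}}]\label{fact:lc}
The infimum $H(\mu)$ is attained by a density $q$ with $\int\psi q\le\int\psi\,d\mu$ for all convex $\psi$. In particular $q$ has mean $m$.
\end{fact}

\begin{fact}[Cordero-Erausquin, Klartag~\cite{CK}; Santambrogio~\cite{San}]\label{fact:mm}
The infimum $\Psi(\mu)$ is attained by a density $\rho=e^{-V}$ with $V$ convex. For $p\sim\rho$, the vector $m+\nabla V(p)$ has law $\mu$.
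\end{fact}

The cited theorems treat centered $\mu$ and unconstrained $\rho$. The form above follows by translating both.

\begin{lemma}\label{lem:range}
For all posterior laws $\mu$ of the target \eqref{eq:target}, $|H(\mu)|+|\Psi(\mu)|\le CnL$ in the coordinates of Section~\ref{sec:red}.
\end{lemma}
\begin{proof}
For the upper bounds take $q$ uniform on $nB$ and $\rho$ uniform on $[-\frac1{2n},\frac1{2n}]^n$.

For the lower bounds, note that $\mu$ is the law of $y_0+\eta Z$ with $Z$ independent of $y_0$. Let $D$ be the convex hull of the support of $\eta Z$. A uniform point of $D$ is a convex combination of the $2n$ vertices, with weights that can be chosen to have equal means. Concavity of $\log q$ and Jensen's inequality give, for each fixed $y_0$,
\[
1\ge\int_{y_0+D}q\ge\operatorname{vol}(D)\exp\bigl(\E_Z\log q(y_0+\eta Z)\bigr).
\]
Hence $H(\mu)\ge\log\operatorname{vol}(D)\ge n\log(\eta/n)$.

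Given $\rho$, take $y_0$ and the index $i$ of $Z$ independent of $p$ and of each other. Let the sign of $Z$ be the sign of $p_i-\operatorname{med}(p_i)$. With $b_i=\E|p_i-\operatorname{med}(p_i)|$, this coupling shows $W(\rho,\mu)\ge\frac{\eta}{2n}\sum_ib_i$. Subadditivity of entropy and comparison with a Laplace law give $\Ent(\rho)\le\sum_i\log(2eb_i)$. Minimizing over the $b_i$ yields $\Psi(\mu)\ge n\log(\eta/(4n))$.
\end{proof}

The next lemma replaces the volume argument of cutting plane methods. A cut helps if its value at the target is much smaller in absolute value than predicted, or if it is negative on average.

\begin{lemma}\label{lem:drop}
Let $y\sim\mu$, and let $\mu'$ be the posterior law of $y$ after some observation. Suppose that $\mu'$ is almost surely not carried by a hyperplane. Let $a$ be a function of the observation with $\|a\|_\mu\le1$, and put $S=\lin{a,y-m}$. Then
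\begin{align}
\E H(\mu')&\le H(\mu)-c\min\{1,(-\E S)_+\}^2,\label{eq:H}\\
\E\Psi(\mu')&\le\Psi(\mu)-\Bigl(\tfrac16\Prob(\|a\|_\mu=1)-\E|S|\Bigr)_+ .\label{eq:Psi}
\end{align}
\end{lemma}
\begin{proof}
Let $q$ be as in Fact~\ref{fact:lc}. For fixed $a$, the variable $\lin{a,x-m}$ under $x\sim q$ is log-concave, has mean zero, and has first absolute moment at most $1$. Such variables have uniformly exponential tails~\cite{Bor}. Therefore $\log\int e^{-r\lin{a,x-m}}q(x)\,dx\le Cr^2$ for $0\le r\le c$. In the definition of $H(\mu')$ use the density proportional to $q(x)e^{-r\lin{a,x-m}}$, and average over the observation. This gives $\E H(\mu')\le H(\mu)+r\E S+Cr^2$. Optimizing $r$ proves \eqref{eq:H}.

Now let $\rho=e^{-V}$ be as in Fact~\ref{fact:mm}, and let $V^*$ be the convex conjugate of $V$. Fenchel's inequality is an equality for the coupling $y=m+\nabla V(p)$. Hence
\[
W(\rho,\mu)=\int V\rho+\int V^*(y-m)\,d\mu .
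\]
Let $\rho_\pm$ be the translates of $\rho$ by $\pm a$, and let $\rho'=\frac12(\rho_++\rho_-)$. This density has mean zero. A point with law $\rho'$ has the form $p\pm a$ with $p\sim\rho$, and
\[
\lin{p\pm a,y-m}\le V(p)+V^*(y-m)+|\lin{a,y-m}| .
\]
Integrating this against any coupling of $\rho'$ and $\mu'$, and averaging over the observation, gives
\begin{equation}\label{eq:W}
\E W(\rho',\mu')\le W(\rho,\mu)+\E|S| .
\end{equation}

It remains to show that $\rho'$ has more entropy than $\rho$. Put
\[
Q(s)=\int\min\{\rho(p),\rho(p+sa)\}\,dp .
\]
The integrand is log-concave in $(p,s)$, so $Q$ is log-concave by Pr\'ekopa's theorem. Also $Q(0)=1$. By Fatou's lemma and Fact~\ref{fact:mm},
\[
\liminf_{s\downarrow0}\frac{1-Q(s)}s=\liminf_{s\downarrow0}\int\frac{|\rho(p+sa)-\rho(p)|}{2s}\,dp
\ge\frac12\int|\lin{a,\nabla V}|\,\rho=\frac{\|a\|_\mu}2 .
\]
Thus $Q(2)\le e^{-\|a\|_\mu}$. The total variation distance between $\rho_+$ and $\rho_-$ is $1-Q(2)$. Pinsker's inequality yields
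\[
\Ent(\rho')-\Ent(\rho)=\tfrac12\sum_\pm\operatorname{KL}(\rho_\pm\|\rho')\ge\tfrac12\bigl(1-e^{-\|a\|_\mu}\bigr)^2 .
\]
The right side exceeds $1/6$ when $\|a\|_\mu=1$. Together with \eqref{eq:W}, this proves \eqref{eq:Psi} without the positive part. The same argument with $a=0$ gives $\E\Psi(\mu')\le\Psi(\mu)$.
\end{proof}

\section{Subgradients from Perturbed Values}\label{sec:sub}

In this section $h\colon\R^n\to\R$ is convex and $2n/\eps$-Lipschitz, with $h(0)=0$. A query at $x$ returns
\[
Y(x)=\text{const}+h(x)+e(x)+\xi .
\]
Here $e$ is a fixed measurable function with $|e|\le\delta_1$, and $\xi$ is fresh noise of mean zero with $|\xi|\le\sigma_1$.

\subsection{The estimator}

Put $\alpha=L^{-3}$ and $s_i=2^{-i}\alpha$ for $0\le i\le L$. One \emph{trial} has two stages.

\paragraph{Choice of scale.} Generate a path
\[
x_0=0,\qquad x_i=x_{i-1}+(s_{i-1}^2-s_i^2)^{1/2}\,w_i .
\]
Test $i$ draws $L$ fresh Gaussian vectors $w$. It is passed if all of them satisfy
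\[
Y(x_i+Ls_iw)+Y(x_i-Ls_iw)-2Y(x_i)\le T .
\]
Run the tests $i=0,1,\dots,L-1$ in order. Stop at the first index whose test is passed, or at $i=L$ if there is none. Let $(x,s)$ be the pair $(x_i,s_i)$ at the stopping index.

\paragraph{Regression.} Write $D(w)=(Y(x+sw)-Y(x-sw))/(2s)$. Let $N=C_1n$ with a large universal integer $C_1$. Start from $v_0=0$ and, for $0\le j<L$, set
\[
v_{j+1}=v_j+\frac1N\sum_{l=1}^N\bigl(D(w_l)-\lin{v_j,w_l}\bigr)w_l
\]
with fresh vectors $w_l$. The trial returns $v_L$.

\medskip
The estimator returns the average $\bar v$ of $k=\lceil L^{27}nT/\eps\rceil$ independent trials. It makes $O(knL^2)$ queries. Each query point is a linear combination of the Gaussian vectors drawn, with absolute coefficients summing to at most $(L+2)\alpha\le1$.

\subsection{Accuracy of the estimator}

\begin{lemma}\label{lem:sub}
Suppose $\Lambda\ge\eps$ and $\Prob(\max\{h(w),h(-w)\}\le\Lambda)\ge3/4$. Then for every fixed $y\in\R^n$,
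\[
\E\bigl(\lin{\bar v,y}-h(y)\bigr)_+\le\frac\Lambda L+\frac{\Lambda|y|}{nL^8}.
\]
\end{lemma}
\begin{proof}
Let $G(r)=\E h(rw)$. This function is convex, nonnegative and nondecreasing on $[0,\infty)$, with $G(0)=0$. Lemma~\ref{lem:tail}, applied to $\max\{h(w),h(-w)\}$, gives
\begin{equation}\label{eq:G}
G(r)\le2rL\Lambda\qquad(r\le1/L).
\end{equation}
For any function $\psi$ of at most linear growth, the sequences $\psi_{s_i}(x_i)$ and $\nabla\psi_{s_i}(x_i)$ are martingales. The tests up to index $i$ are independent of the later increments of the path. By optional stopping,
\begin{equation}\label{eq:stop}
\E\psi_s(x)=\psi_\alpha(0),\qquad\E\nabla\psi_s(x)=\nabla\psi_\alpha(0).
\end{equation}

\emph{Step 1: the scale is rarely small.} Define
\[
\varphi_i(w)=h(x_i+Ls_iw)+h(x_i-Ls_iw)-2h(x_i)\ge0 .
\]
The tested quantity differs from $\varphi_i(w)$ by at most $4(\delta_1+\sigma_1)\le T/4$. We regard the whole path and all tests as generated in advance. Then
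\[
\E\varphi_i(w)=2\bigl(G(r_2)-G(r_1)\bigr),\qquad r_1^2=\alpha^2-s_i^2,\quad r_2^2=r_1^2+L^2s_i^2 .
\]
Suppose $Ls_i\le\alpha$. Then $\alpha/2\le r_1\le r_2\le2\alpha$ and $r_2-r_1\le L^2s_i^2/\alpha$. By \eqref{eq:G}, the slope of $G$ on $[0,2\alpha]$ is at most $G(4\alpha)/(2\alpha)\le\Lambda/(2\alpha)$. Hence $\E\varphi_i(w)\le L^2s_i^2\Lambda/\alpha^2$.

Test $i$ can fail only if one of its $L$ vectors has $\varphi_i(w)>T/2$. Markov's inequality gives
\[
\Prob(\text{test $i$ fails})\le2L^3\,\frac{s_i^2}{\alpha^2}\,\frac\Lambda T .
\]
If $Ls_i>\alpha$ this bound is trivial, since $\Lambda\ge T$. Summing over the scales,
\begin{equation}\label{eq:scale}
\E s^{-2}\le\alpha^{-2}+\sum_{i<L}4s_i^{-2}\,\Prob(\text{test $i$ fails})\le9L^{10}\Lambda/T .
\end{equation}

\emph{Step 2: the regression is accurate.} Let $\varphi$ be the function $\varphi_i$ at the stopping index. Call the trial \emph{certified} if $\gamma\{\varphi\le2T\}\ge3/4$. An index violating this condition passes its test with probability at most $(3/4)^L$. At $i=L$ the condition holds by the Lipschitz bound. So the trial is certified except with negligible probability.

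Condition on $(x,s)$, and let $b$ be a subgradient of $h$ at $x$. The two remainders $h(x\pm sw)-h(x)\mp s\lin{b,w}$ are nonnegative, and their sum is $\varphi(w/L)$. Therefore
\[
D(w)=\lin{b,w}+R(w),\qquad|R(w)|\le\bigl(\varphi(w/L)+\delta_1+\sigma_1\bigr)/s .
\]
If the trial is certified, Lemma~\ref{lem:tail} gives $\|R\|_4\le A:=5T/s$. Otherwise the Lipschitz bound gives $\|R\|_4\le A:=5T/s+Cn^{3/2}/\eps$.

Put $v^*=\nabla(h+e)_s(x)=\E[D(w)w]$. Then $|v^*-b|\le A$ and $\E[v_{j+1}\mid v_j]=v^*$. By Cauchy--Schwarz, for every vector $y$,
\begin{equation}\label{eq:var}
\E\bigl[\lin{v_{j+1}-v^*,y}^2\mid v_j\bigr]\le\frac{C|y|^2}{N}\bigl(A^2+|v_j-v^*|^2\bigr).
\end{equation}
Sum this over an orthonormal basis. For large $C_1$ we obtain
\[
\E|v_{j+1}-v^*|^2\le\tfrac12\bigl(A^2+\E|v_j-v^*|^2\bigr).
\]
Since $|v^*|\le2n/\eps+\delta_1/s$, it follows that $\E|v_{L-1}-v^*|^2\le2A^2$. One more use of \eqref{eq:var} gives $\E\lin{v_L-v^*,y}^2\le C|y|^2A^2/n$.

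\emph{Step 3: the perturbation averages out.} We now remove the conditioning. Let
\[
X=\lin{v_L-\nabla h_s(x),y}=\lin{v_L-v^*,y}+\lin{\nabla e_s(x),y}.
\]
For every $r>0$ we have $|\nabla e_r|\le\delta_1/r$. By \eqref{eq:stop} and \eqref{eq:T},
\[
|\E X|=|\lin{\nabla e_\alpha(0),y}|\le\frac{\delta_1|y|}\alpha\le\frac{\Lambda|y|}{nL^9}.
\]
We use $\delta_1^2\le T^2/n$, Step 2 and \eqref{eq:scale}. Uncertified trials contribute only a negligible multiple of $|y|^2$ in addition, so
\[
\E X^2\le C|y|^2\,\frac{T^2}n\,\E s^{-2}\le C|y|^2L^{10}\,\frac{T\Lambda}n .
\]
The average $\bar X$ over the $k$ trials thus satisfies
\begin{equation}\label{eq:X}
\E|\bar X|\le\frac{\Lambda|y|}{nL^9}+C|y|L^5\sqrt{\frac{T\Lambda}{nk}}\le\frac{\Lambda|y|}{nL^8}.
\end{equation}

\emph{Step 4: each trial gives a valid cut.} Let $\psi(x')=h(2x')-2h(x')$, which is nonnegative. At every point $x'$ where $h$ is differentiable, convexity gives
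\[
\lin{\nabla h(x'),y}\le h(y)-h(x')+\lin{\nabla h(x'),x'}\le h(y)+\psi(x').
\]
Smoothing yields $\lin{\nabla h_s(x),y}\le h(y)+\psi_s(x)$. By \eqref{eq:stop} and \eqref{eq:G}, $\E\psi_s(x)\le G(2\alpha)\le\Lambda/L$. Averaging over the trials and adding \eqref{eq:X} proves the lemma.
\end{proof}

The proof does not show that $\bar v$ is close to its mean, and this is not needed. Different trials may find different affine pieces of $h$, and each of them is a valid cut. Only the estimation error has to average out.

\section{Convergence}\label{sec:conv}

\subsection{Single step progress}

Put $\Phi=H+\Psi$, evaluated in the coordinates of Section~\ref{sec:red}. The statement of Lemma~\ref{lem:drop} is invariant under affine changes of coordinates.

\begin{lemma}\label{lem:step}
If the algorithm does not return in step 1, then the posterior $\mu'$ after the round satisfies $\E\Phi(\mu')\le\Phi(\mu)-c$.
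\end{lemma}
\begin{proof}
All probabilities are conditional on the past rounds, and we use the coordinates of Lemma~\ref{lem:metric}. By part (ii) of that lemma, the round is skipped with negligible probability. If it is not skipped, then $\kappa(u)\le1/L$, and every query point has $\kappa$-norm at most $(\theta+M)L^2\le1/2$. By part (iii), all query points then lie in $K'$.

For the analysis, extend $f$ from $K'$ to $\R^n$ by $x\mapsto\min_{x'\in K'}\{f(x')+\frac{2n}\eps|x-x'|\}$. The extension is convex, $2n/\eps$-Lipschitz and at least $f^\circ$. Consider an idealized round that is never skipped and receives exact values of the extension outside $K'$. It agrees with the real round unless the latter is skipped. Define
\[
a=\frac v{\max\{\|v\|_\mu,\Lambda\}},\qquad S=\lin{a,y},
\]
with $a=0$ for a skipped round. Then $a$ is a function of the observations of the real round, and $\|a\|_\mu\le1$.

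\emph{Step 1: the cut is almost valid.} Let $h(w)=f(u+Mw)-f(u)$ and $\varphi_M(w)=\max\{h(w),h(-w)\}$. By \eqref{eq:T}, $\Lambda\ge\max_j\varphi_M(w_j)$. So $\Lambda$ satisfies the hypothesis of Lemma~\ref{lem:sub} except with probability $(3/4)^L$. Let
\[
\Delta=\frac1\Lambda\bigl(\lin{v,y-u}-f(y)+f(u)\bigr)_+
\]
if this hypothesis holds, and $\Delta=0$ otherwise. We apply Lemma~\ref{lem:sub} at the point $(y-u)/M$, conditionally on the instance, $y$, $u$ and $\Lambda$. Since $\E|y|=n$ and $\E|u|\le n$, this gives
\begin{equation}\label{eq:Delta}
\E\Delta\le\frac1L+\frac{\E|y-u|}{nL}\le\frac3L .
\end{equation}
Call the round \emph{regular} if it is not skipped and the hypothesis holds. In a regular round $\lin{v,u}\le\|v\|_\mu/L$, and therefore
\begin{equation}\label{eq:S}
S\le\frac1L+\Delta-\frac{f(u)-f(y)}{\max\{\|v\|_\mu,\Lambda\}} .
\end{equation}
Recall that $f(u)-f(y)\ge-\eps/L$ and $\Lambda\ge\eps$. Irregular rounds have negligible probability for every instance and every $y$. Moreover $|S|\le|y|$ always, by Lemma~\ref{lem:metric}(i). It follows that
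\begin{equation}\label{eq:plus}
\E S_+\le6/L .
\end{equation}

\emph{Step 2: with constant probability, $\Lambda$ is at most twice the gap at $u$.} Fix an instance with $f(0)>f^\circ+3\eps$. Put
\[
F(x)=\max\{f(x),f(-x)\}-f^\circ .
\]
This function is even and convex. So it is nondecreasing along rays from the origin, and $F>3\eps$. Choose $\lambda_0$ with $\Prob(F(\theta z/2)\le\lambda_0)\ge3/4$ and $\Prob(F(\theta z/2)\ge\lambda_0)\ge1/4$. Consider the event
\begin{equation}\label{eq:good}
F(\theta z/2)\ge\lambda_0,\qquad f(u)\ge f(-u),\qquad F((1+\beta)u)\le2F(u).
\end{equation}
By the symmetry $z\mapsto-z$, the first two conditions hold together with probability at least $1/8$. If $\kappa(z)\le L^2$, then $3\eps<F\le1$ on the segment $[0,\theta z]$. In that case the third condition fails for at most $\log_2(1/\eps)\le L$ of the $\lfloor L^2/2\rfloor$ values of $t$. Hence \eqref{eq:good} has probability at least $1/9$.

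On this event put $\lambda=F(u)=f(u)-f^\circ$, so that $\lambda\ge\lambda_0$ and $\lambda>3\eps$. With $b=\beta/(2(1+\beta))$ we have
\[
u\pm b\theta w=\frac1{1+\beta}\,(1+\beta)u+\frac\beta{1+\beta}\Bigl(\pm\frac{\theta w}2\Bigr).
\]
If $F(\theta w/2)\le\lambda_0$, convexity gives $F(u\pm b\theta w)\le2\lambda$. Thus the even convex function $w\mapsto\max_\pm f(u\pm b\theta w)-f(u)$ is at most $\lambda$ with probability at least $3/4$. Since $M\le b\theta/L$, Lemma~\ref{lem:tail} shows that $\varphi_M(w_j)\le\lambda$ for all $j$, except with negligible probability. Then $\Lambda\le\lambda+2\eps\le2\lambda$.

The instances with $f(0)>f^\circ+3\eps$ have probability at least $1/10$. So with probability at least $1/100$ the round is regular and
\begin{equation}\label{eq:gap}
f(u)-f(y)\ge\lambda-\eta\ge\tfrac23\lambda\ge\tfrac13\Lambda .
\end{equation}

\emph{Step 3: one of the potentials drops.} On the event \eqref{eq:gap} there are two cases. Either $\|a\|_\mu=1$, or $\|v\|_\mu<\Lambda$ and \eqref{eq:S} gives $S\le1/L+\Delta-1/3$. In both cases
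\[
\mathbf 1\{\|a\|_\mu=1\}+3S_-\ge1-3/L-3\Delta ,
\]
where $S_-=\max\{-S,0\}$. With \eqref{eq:Delta} we obtain, for large $L$,
\[
\Prob(\|a\|_\mu=1)+3\,\E S_-\ge\frac1{200}.
\]
If $\E S_-\ge1/4000$, then $-\E S\ge1/5000$ by \eqref{eq:plus}, and $H$ drops by a constant by \eqref{eq:H}. Otherwise $\Prob(\|a\|_\mu=1)\ge17/4000$ and $\E|S|\le1/4000+6/L$, and $\Psi$ drops by a constant by \eqref{eq:Psi}. By Lemma~\ref{lem:drop}, neither potential increases in expectation.
\end{proof}

\subsection{Global convergence}\label{sec:global}

\begin{proposition}\label{prop:bayes}
There is a number $N_0=O(n^2L^3+n^3L^{30}T/\eps)$ with the following property. For every finitely supported prior, some algorithm makes at most $N_0$ reduced queries and returns $m\in K'$ with $f(m)\le f^\circ+3\eps$ with probability at least $4/5$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:range} and~\ref{lem:step}, the expected number of rounds is at most $CnL$. We abort after ten times as many rounds. By Markov's inequality this happens with probability at most $1/10$. By the stopping rule, the probability of returning a bad point is at most $1/10$. Each round makes $O(knL^2)=O(nL^2+n^2L^{29}T/\eps)$ reduced queries.
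\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round the output to the net. This increases $f$ by at most $\delta_0$, so a successful output has value at most $\inf_Kf+5\eps$.

Let $\mathcal D$ be the set of deterministic algorithms that make at most $N_0$ reduced queries and output a net point. This set is finite. Each instance determines a vector in $[0,1]^{\mathcal D}$, whose entries are the probabilities of reaching accuracy $5\eps$. Apply Proposition~\ref{prop:bayes} and fix the internal randomness of the algorithm. It follows that every finite convex combination of these vectors has an entry of at least $4/5$.

So the convex hull of these vectors is disjoint from the open convex set of vectors with all entries below $4/5$. A separating hyperplane has a nonnegative normal. After normalization, this is a probability distribution on $\mathcal D$ with success probability at least $4/5$ on \emph{every} instance. Undoing the conditioning of the noise in Section~\ref{sec:red} leaves probability at least $3/4$.

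It remains to count queries. If $\sigma\le\eps/L$, a reduced query costs one query, and $T\le C(\sqrt n\,\delta+\sqrt L\,\sigma+\eps/n^{3/2})$. This gives the first three terms of the bound. If $\sigma>\eps/L$, a reduced query costs at most $2L^2\sigma^2/\eps^2$ queries, and $T\le\eps$. This gives the last term.
\end{proof}

\subsection{Discussion of the results}

The number of rounds is $\tilde O(n)$ at every admissible error level, as for a cutting plane method with exact subgradients. The errors affect only the cost of one cut. For $\sigma=0$ this is $\tilde O(n)$ queries for each of $\tilde O(1+n^{3/2}\delta/\eps)$ trials. The largest tolerance therefore costs $\tilde O(\sqrt n)$ trials, which accounts for the exponent $5/2$.

It is essential that $g$ is fixed in advance. Identity \eqref{eq:stop} is applied to $e$, and it would fail for errors chosen in reaction to earlier queries.

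The bound depends on $K$ only through its dimension, and on $f$ only through its range. No smoothness or condition number enters. The failure probability can be reduced to $p$ by making $O(\log(1/p))$ independent runs and comparing the outputs by averaged queries. We have not tried to optimize the powers of $L$.

\section{Discussion and Conclusion}\label{sec:disc}

We have shown that a variable metric scheme minimizes constrained, non-smooth, approximately convex functions with $\tilde O(n^{5/2})$ evaluations at the optimal error tolerance, up to logarithmic factors. For errors smaller by a factor $\sqrt n$, it attains the optimal count $\tilde O(n^2)$.

Three questions are left open. First, we do not know whether $\tilde O(n^2)$ evaluations suffice at tolerance $\eps/n$. We have no lower bound beyond the one for exact values. Second, our algorithm comes from a minimax argument, and it would be valuable to reach the same bound in polynomial time. Third, for $\sigma\ge\eps$ our bound $\tilde O(n^3\sigma^2/\eps^2)$ only matches the exponent of~\cite{FHLM}. It does not close the gap to the lower bound of~\cite{RH}.

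\end{document}
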